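\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}\newtheorem{Def}{Definition}
\theoremstyle{plain}\newtheorem{Th}{Theorem}
\theoremstyle{remark}\newtheorem{Rem}{Fact}
\theoremstyle{plain}\newtheorem{Le}{Lemma}
\theoremstyle{plain}\newtheorem{Cor}{Corollary}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Ces}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title{Zalcwasser's summability problem\\ for convex sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Zalcwasser asked in 1936 how sparse a sequence $\{n_k\}$ may be if the arithmetic means of the Fourier sums $S_{n_k}f$ are to converge almost everywhere for every integrable~$f$. Using the one-sided multipliers from Osipov's version of the Littlewood--Paley--Rubio de Francia inequality, we prove that every convex sequence has this property, even for Ces\`aro means of any positive order. In fact, it suffices that $n_{k+1}/n_k\ge 1+c/k$, and here $c/k$ cannot be replaced by any sequence that is $o(1/k)$.
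\end{abstract}

\section{History}\label{Hist}
Let $1\le n_1<n_2<\cdots$ be integers. For an integrable function~$f$ on $\T=\mathbb{R}/\mathbb{Z}$, we consider the partial sums
$$
	S_nf(x)=\sum_{|\xi|\le n}\widehat f(\xi)e(\xi x),\qquad e(t)=e^{2\pi it}.
$$
Kolmogorov (see~\cite{Ko}) showed that they may be unbounded almost everywhere, and divergence persists along any subsequence fixed in advance (see~\cite{Go}). Averaging restores convergence: by the Fej\'er--Lebesgue theorem,
\begin{equation}\label{Zal}
	\frac1N\sum_{k=1}^N S_{n_k}f\to f\quad\mbox{a.e. for every}\quad f\in L^1(\T),
\end{equation}
provided $n_k=k$. In 1936, Zalcwasser (see~\cite{Za}) proved~\eqref{Zal} for $n_k=k^2$ and asked how sparse the sequence may be. For $f\in L^p$, $p>1$, the question has since been disposed of by the Carleson--Hunt theorem, so the difficulty lies in~$L^1$.

The problem is traditionally studied for \emph{convex} sequences, i.e., for those whose gaps $n_{k+1}-n_k$ do not decrease. For them, the parallel question about uniform convergence has a complete answer. The means converge uniformly for every continuous function if and only if
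\begin{equation}\label{Salem}
	\log n_k=O(\sqrt k\,).
\end{equation}
This is due to Salem~\cite{Sa}, Zagorodnii and Trigub, Carleson, and Belinsky; see the account in~\cite{Ga1}.

Less was known about~\eqref{Zal}. In 1997, Belinsky (see~\cite{Be}) found a sequence growing like $\exp(k^{1/3})$ for which it is true, and conjectured that~\eqref{Salem} governs convex sequences in the integrable case as well. In 2019, G\'at (see~\cite{Ga1}) proved~\eqref{Zal} under the condition
\begin{equation}\label{Gat}
	n_{k+1}\ge(1+k^{-\delta})\,n_k,\qquad 0<\delta<\tfrac12.
\end{equation}
Such sequences violate~\eqref{Salem}, so that condition is not necessary for convergence almost everywhere. Later he showed (see~\cite{Ga2}) that~\eqref{Zal} fails for some increasing sequence. To our knowledge, it has remained open whether~\eqref{Zal} is true for all convex sequences, or even for all those satisfying~\eqref{Salem}.

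Our tool comes from a different subject. Rubio de Francia~\cite{Ru} proved a one-sided Littlewood--Paley inequality for arbitrary disjoint intervals, and Osipov~\cite{Os} extended it to Morrey--Campanato spaces. The extension rests on the following idea. The indicator of an interval is split into parts each of which jumps at one end only, and that end is shifted to the origin. The resulting kernels are smooth uniformly in the interval. The parts are then cut into smaller pieces, which are estimated and merged again.

We apply this scheme to the intervals $[-n_k,n_k]$. It shows that~\eqref{Zal} is true for \emph{every} convex sequence, and that~\eqref{Gat} may be relaxed up to $\delta=1$ inclusive, but no further. We will also see that the growth of the sequence is never an obstacle in itself. What must be limited is the tendency of its terms to gather in clusters.

\section{Preliminaries}\label{Prelim}
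We write $|t|_\T$ for the distance from $t$ to the nearest integer, and we put $n_k=0$ for $k\le0$. The positive integers are split into the blocks
$$
	B_m=\{2^m,\dots,2^{m+1}-1\},\qquad m=0,1,2,\dots.
$$

\paragraph{Ces\`aro means.}
Let $A_n^\alpha=\binom{n+\alpha}{n}$. For $\alpha>0$ and a numerical sequence $z=\{z_k\}_{k\ge1}$, we set
$$
	\Ces_N^\alpha z=\frac1{A_{N-1}^\alpha}\sum_{k=1}^N A_{N-k}^{\alpha-1}z_k,\qquad
	\Ces_*^\alpha z=\sup_N|\Ces_N^\alpha z|.
$$
If $z_k=S_{n_k}f(x)$, these quantities are denoted by $\sigma_N^\alpha f(x)$ and $\sigma_*^\alpha f(x)$. Thus, the left side of~\eqref{Zal} is $\sigma_N^1f$.

We recall some standard properties (see Chapter~III of~\cite{Zy}). The weights in $\Ces_N^\alpha$ are positive and add up to~$1$, the method preserves limits, and $\Ces_*^\beta z\le\Ces_*^\alpha z$ for $\beta>\alpha$. Also, $A_n^\alpha\asymp(n+1)^\alpha$ for $\alpha>-1$, and $A_n^{\alpha-1}$ is nonincreasing in~$n$ for $0<\alpha\le1$.

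We are going to control $\Ces_*^\alpha z$ by two quantities:
$$
	X(z)=\sup_m\,2^{-m}\max_{N\in B_m}\Big|\sum_{k=2^m}^Nz_k\Big|,\qquad
	Y_p(z)=\sup_m\Big(2^{-m}\sum_{k\in B_m}|z_k|^p\Big)^{1/p}.
$$
\begin{Rem}\label{CesFact}
If $0<\alpha\le1$, $p>1/\alpha$, and $0<\eta\le1$, then
$$
	\Ces_*^\alpha z\le C_{\alpha,p}\big(\eta^{\alpha-1}X(z)+\eta^{\alpha-1/p}\,Y_p(z)\big).
$$
\end{Rem}
\begin{proof}
Summing over the blocks, we see that for every~$N$
$$
	\Big|\sum_{k\le N}z_k\Big|\le2NX(z),\qquad \sum_{k\le N}|z_k|^p\le2NY_p(z)^p.
$$
On the indices with $N-k+1>\eta N$, the coefficients $A_{N-k}^{\alpha-1}$ are monotone and do not exceed $C(\eta N)^{\alpha-1}$. By Abel summation, these indices contribute at most $C(\eta N)^{\alpha-1}NX(z)$ to $\sum A_{N-k}^{\alpha-1}z_k$. By H\"older's inequality, the other indices contribute at most
$$
	C\Big(\sum_{1\le n\le\eta N}n^{(\alpha-1)p'}\Big)^{1/p'}N^{1/p}\,Y_p(z)\le C(\eta N)^{\alpha-1/p}N^{1/p}\,Y_p(z),
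$$
because $(\alpha-1)p'>-1$. It remains to divide by $A_{N-1}^\alpha\asymp N^\alpha$.
\end{proof}

\paragraph{Clusters.}
Next, we introduce the characteristic of the sequence in terms of which the general result is stated.
\begin{Def}
For $0<\eps\le\frac12$ and $s\ge1$, put
$$
	w_k(\eps)=n_k-n_{k-\lfloor\eps k\rfloor},\qquad
	E(\eps,s)=\{k\ge1\colon w_k(\eps)\le s\le2n_k\}.
$$
The \emph{cluster function} of the sequence $\{n_k\}$ is
$$
	L(\eps)=\sup_{s\ge1}\sum_{k\in E(\eps,s)}\frac1k.
$$
\end{Def}
Roughly, $L(\eps)$ is the largest number of blocks that, for one and the same~$s$, consist of frequencies at least~$s/2$ and are covered by clusters of length~$s$, each holding an $\eps$th part of the block. We need a version of this definition with tails. Here and below, $1/0=\infty$.
\begin{Rem}\label{TailFact}
For every integer $u\ge0$, we have
$$
	\sum_{k\ge1}\frac1k\,\min\Big\{1,\frac{n_k}{2^u}\Big\}\min\Big\{1,\frac{2^u}{w_k(\eps)}\Big\}\le6L(\eps).
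$$
\end{Rem}
\begin{proof}
Fix $k$. Since $w_k(\eps)<n_k$, the integers $v\ge0$ with $k\in E(\eps,2^v)$ form a nonempty interval. Let $v$ be its element nearest to~$u$. If $v<u$, then $n_k<2^v$. If $v>u$, then $w_k(\eps)>2^{v-1}$. In any case, the product of the two minima is at most $2\cdot2^{-|v-u|}$. Grouping the indices~$k$ according to~$v$, we get the claim.
\end{proof}

\paragraph{One-sided multipliers.}
We fix an even function $\psi\in C^\infty(\mathbb{R})$ such that $0\le\psi\le1$, $\psi\equiv1$ on $\big[-\frac12,\frac12\big]$, and $\psi\equiv0$ outside $\big[-\frac34,\frac34\big]$. For $s>0$, let $P_s$ be the operator with the multiplier $\psi(\xi/s)$, and let $P_0=0$. The kernel of~$P_s$ is the periodization of $s\psi^\vee(st)$, so these operators are uniformly bounded on~$L^\infty$. We put
$$
	T_s=\Pi P_s,
$$
where $\Pi$ is the Riesz projection onto the frequencies $\xi\le0$. The multiplier of~$T_s$ is supported in $(-s,0]$ and has a single jump, at the origin.
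\begin{Le}\label{Smooth1}
The kernel $K_s$ of $T_s$ satisfies $|K_s'(t)|\le C|t|_\T^{-2}$, where $C$ does not depend on~$s$.
\end{Le}
This standard estimate is checked in the last section.

\paragraph{Results used without proof.}
Besides textbook facts, which can be found in~\cite{Zy}, and classical estimates for primes, we rely on three theorems. The first is the Carleson--Hunt inequality (see~\cite{Ca,Hu})
\begin{equation}\label{CH}
	\big\|\sup_n|S_ng|\big\|_2\le C\|g\|_2.
\end{equation}
The other two are required only for counterexamples. By Kolmogorov's theorem~\cite{Ko}, there is $f\in L^1(\T)$ with $\sup_n|S_nf|=\infty$ a.e. Stein's theorem~\cite{St} concerns a sequence of bounded operators~$U_N$ on $L^1(\T)$ that commute with translations. It says that if $\sup_N|U_Nf|$ is not of weak type $(1,1)$, then $\limsup_N|U_Nf|=\infty$ a.e. for some $f\in L^1(\T)$.

\section{Main result and its discussion}
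We begin with the version whose hypothesis is the easiest to verify.
\begin{Th}\label{MainT}
Suppose that for some $c\in(0,1]$ and all $k\ge1$,
\begin{equation}\label{Gap}
	n_{k+1}\ge\Big(1+\frac ck\Big)n_k.
\end{equation}
Then for every $\alpha>0$ and every $f\in L^1(\T)$, we have $\sigma_N^\alpha f\to f$ a.e. Moreover,
\begin{equation}\label{Weak}
	\big|\{\sigma_*^\alpha f>\lambda\}\big|\le\frac{C}{\lambda}\|f\|_1,\qquad\lambda>0,
\end{equation}
where $C$ depends only on $c$ and~$\alpha$.
\end{Th}
For a convex sequence, we have
$$
	n_k\le n_1+(k-1)(n_{k+1}-n_k)\le kn_1(n_{k+1}-n_k),
$$
which is~\eqref{Gap} with $c=1/n_1$. This answers Zalcwasser's question in the convex case.
\begin{Cor}
If $\{n_k\}$ is convex, then for every $f\in L^1(\T)$ and every $\alpha>0$ the sequence $\{S_{n_k}f\}$ is $(C,\alpha)$-summable to~$f$ almost everywhere. In particular, \eqref{Zal} is true.
\end{Cor}

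The final version of the result does not restrict individual gaps at all.
\begin{Th}\label{ExMainT}
Suppose that for some $\gamma\in[0,1)$ and $L_0<\infty$,
\begin{equation}\label{Cluster}
	L(\eps)\le L_0\,\eps^{-\gamma},\qquad 0<\eps\le\tfrac12.
\end{equation}
Then the conclusions of Theorem~\textup{\ref{MainT}} hold true, with $C$ depending only on $L_0$, $\gamma$, and~$\alpha$.
\end{Th}
Theorem~\ref{MainT} is a particular case of it, by the first part of the next observation.
\begin{Rem}
We have $L(\eps)\le C\log(1/\eps)$ in each of the following cases: (a)~condition~\eqref{Gap} is fulfilled (then $C$ depends only on~$c$); (b)~$n_k$ is the $k$th prime.
\end{Rem}
\begin{proof}
The indices $k<4\eps^{-2}$ contribute at most $C\log(1/\eps)$. Consider the other elements of $E(\eps,s)$. For them, $\ell=\lfloor\eps k\rfloor\ge\eps k/2\ge\sqrt k$.

In case~(a), we have $\log(n_{k+1}/n_k)\ge c/(2k)$. Hence $\log(n_k/n_{k-\ell})\ge c\eps/4$ and $w_k(\eps)\ge c\eps n_k/8$. So all the indices in question satisfy $s/2\le n_k\le8s/(c\eps)$. If $k_1$ and $k_2$ are the smallest and the largest of them, then
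$$
	\sum_{k_1\le k<k_2}\frac1k\le\frac2c\log\frac{n_{k_2}}{n_{k_1}}\le\frac2c\log\frac{16}{c\eps}.
$$

In case~(b), we use the Brun--Titchmarsh inequality (see~\cite{MV}): an interval $(x,x+y]$ with $x>0$, $y>1$ contains at most $2y/\log y$ primes. Since $w_k(\eps)\ge\ell$, it gives $w_k(\eps)\ge\frac12\ell\log\ell\ge\frac18\eps k\log k$. By Chebyshev's estimate $n_k\asymp k\log k$, we get $s/2\le n_k\le Cs/\eps$ and then $k_2/k_1\le C/\eps$.
\end{proof}
\begin{Cor}
For every $f\in L^1(\T)$ and every $\alpha>0$, the partial sums with prime indices are $(C,\alpha)$-summable to~$f$ almost everywhere.
\end{Cor}

Both hypotheses are sharp in their scales. The next theorem refines G\'at's counterexample in~\cite{Ga2}.
\begin{Th}\label{SharpT}
Each of the following two conditions is satisfied by a sequence~$\{n_k\}$ for which some $f\in L^1(\T)$ has $\limsup_N|\sigma_N^1f|=\infty$ a.e.\textup:
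\begin{enumerate}
\item[\textup{1)}] $n_{k+1}\ge(1+c_k/k)\,n_k$ for all~$k$, where $\{c_k\}$ is any given sequence of positive numbers tending to zero\textup;
\item[\textup{2)}] $L(\eps)\le5/\eps$ for $0<\eps\le\frac12$.
\end{enumerate}
\end{Th}
We do not claim that~\eqref{Cluster} is necessary for an individual sequence, and we do not describe all sequences that satisfy~\eqref{Zal}. Nor do we assert convergence at every Lebesgue point.

\paragraph{Comparison with earlier arguments.}
The plan of combining the Calder\'on--Zygmund decomposition with the near orthogonality of the differences between $S_{n_k}f$ and de la Vall\'ee-Poussin means is taken from G\'at~\cite{Ga1}. Replacing a modulated function by its averages over stopping intervals goes back to Carleson~\cite{Ca}, and the error is estimated by the Marcinkiewicz function, as in the theory of strong summability (see~\cite{Zy}). From~\cite{Os} and~\cite{Ru} we take the scheme described in Section~\ref{Hist}, although the theorems of those papers are not used.

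The additional ingredient is the choice of the pieces. We cut the $k$th multiplier at the scales $n_k-n_{k-\ell}$, $\ell=1,2,4,\dots$, which are dyadic in the index rather than in the frequency. For fixed~$\ell$, the pieces then fall into $\ell$ families with disjoint spectra, whatever the sequence may be. The hypothesis is needed only at the last step, in order to sum over the blocks.

\paragraph{The role of the shifts.}
The part of the Dirichlet kernel that corresponds to the jump at~$n$ is $e(nt)K_n(t)$. These kernels have no smoothness uniform in~$n$, while the shifted kernels~$K_n$ do. So, outside an exceptional set, we may replace $e(-n_k\cdot)f$ with a bounded function~$h_k$. The price is that the functions~$h_k$ depend on~$k$, and $\sup_k|T_{n_k}h_k|$ may well be infinite.

For this reason, the factors $e(n_kx)$ must be restored afterwards: they are the source of cancellation. For example, if $n_{k+1}>4n_k$, then the functions $e(n_k\cdot)T_{n_k}h_k$ have disjoint spectra, and the average of $N$ of them has $L^2$-norm at most $N^{-1/2}\max_k\|h_k\|_2$.

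\section{Decomposition of $S_{n_k}$}\label{Decomp}
We start proving Theorem~\ref{ExMainT}. Convergence is clear for trigonometric polynomials, so it suffices to establish~\eqref{Weak}. We may assume that $0<\alpha\le1$ and $\lambda>\|f\|_1$. Until the end of Section~\ref{Conc}, constants may depend on $L_0$, $\gamma$, and~$\alpha$. We will show that
\begin{equation}\label{Goal}
	\big|\{\sigma_*^\alpha f>C\lambda\}\big|\le C\|f\|_1/\lambda.
\end{equation}

The Calder\'on--Zygmund decomposition provides disjoint dyadic intervals~$Q$ and a representation $f=g+b$, $b=\sum_Qb_Q$, where $b_Q$ is supported on~$Q$ and
\begin{gather*}
	\|g\|_\infty\le2\lambda,\qquad\|g\|_1\le\|f\|_1,\qquad\sum_Q|Q|\le\|f\|_1/\lambda,\\
	\int b_Q=0,\qquad\|b_Q\|_1\le4\lambda|Q|.
\end{gather*}
By~\eqref{CH}, we have $\|\sigma_*^\alpha g\|_2^2\le C\lambda\|f\|_1$. Thus, it remains to prove~\eqref{Goal} with $\sigma_*^\alpha b$ on the left.

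First, we separate the two ends of $[-n,n]$. Put
$$
	R_nb(x)=e(nx)\,T_n\big(e(-n\cdot)b\big)(x).
$$
The multiplier of~$R_n$ equals $\psi(1-\xi/n)$ for $0<\xi\le n$ and vanishes elsewhere. Therefore,
$$
	S_nb=V_nb+R_nb+\overline{R_n\overline b},
$$
where $V_n$ has the multiplier $\varphi(\xi/n)$ with $\varphi(y)=\big(1-\psi(1-|y|)\big)\chi_{[-1,1]}(y)$. The function~$\varphi$ equals~$1$ on $\big[-\frac14,\frac14\big]$, vanishes outside $\big[-\frac12,\frac12\big]$, and is smooth. So $\sup_n|V_nb|$ is dominated by the Hardy--Littlewood maximal function of~$b$, which is of weak type $(1,1)$. Since $\overline b$ has the same properties as~$b$, it suffices to estimate $\Ces_*^\alpha\{R_{n_k}b\}$.

Next, we average the shifted function over the intervals~$Q$. We set
$$
	h_k=\sum_Q\beta_{k,Q}\,\chi_Q,\qquad
	\beta_{k,Q}=\frac1{|Q|}\int_Qb_Q(y)e(-n_ky)\,dy.
$$
Because $b_Q$ has zero integral, we may subtract a constant from $e(-n_ky)$ here. This gives
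\begin{equation}\label{Beta}
	|\beta_{k,Q}|\le C\lambda\min\{1,n_k|Q|\}.
\end{equation}
In particular, $\|h_k\|_\infty\le C\lambda$.
\begin{Le}\label{Replace}
Outside a set of measure at most $C\|f\|_1/\lambda$, we have
$$
	\sup_k\big|R_{n_k}b(x)-e(n_kx)T_{n_k}h_k(x)\big|\le C\lambda.
$$
\end{Le}
\begin{proof}
Let $\Omega$ be the union of the sets $\{x\colon\dist(x,Q)\le|Q|\}$, so that $|\Omega|\le3\sum_Q|Q|$. Each function $e(-n_k\cdot)b_Q-\beta_{k,Q}\chi_Q$ is supported on~$Q$, has zero integral, and has $L^1$-norm at most $8\lambda|Q|$. By Lemma~\ref{Smooth1}, for $x\notin\Omega$ the supremum in question does not exceed
$$
	C\lambda\sum_Q\frac{|Q|^2}{\dist(x,Q)^2}.
$$
The integral of the last sum over $\T\setminus\Omega$ is at most $2\sum_Q|Q|$, and Chebyshev's inequality finishes the proof.
\end{proof}

Finally, we cut the one-sided multipliers into pieces. For $k\in B_m$ and $j\ge1$, put
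$$
	\ell_{m,j}=\lfloor2^{m+2-j}\rfloor,\qquad s_{k,j}=n_k-n_{k-\ell_{m,j}}.
$$
The numbers $s_{k,j}$ do not increase with~$j$. Also, $s_{k,1}=n_k$ and $s_{k,j}=0$ for $j>m+2$. Hence
\begin{equation}\label{Pieces}
	e(n_k\cdot)T_{n_k}h_k=\sum_{j\ge1}g_{k,j},\qquad
	g_{k,j}=e(n_k\cdot)\big(T_{s_{k,j}}-T_{s_{k,j+1}}\big)h_k,
\end{equation}
where only finitely many terms are nonzero for each~$k$. We record two properties of this decomposition. The spectrum of~$g_{k,j}$ lies in the interval $(n_{k-\ell_{m,j}},n_k]$, and
\begin{equation}\label{Width}
	s_{k,j+1}\ge w_k(2^{-j}).
\end{equation}
The latter is true because $\lfloor2^{-j}k\rfloor\le\lfloor2^{m+1-j}\rfloor=\ell_{m,j+1}$.

\section{Merging the pieces}\label{Merge}
The following statement does not require any hypothesis on the sequence.
\begin{Le}\label{MergeL}
Let $\ell\ge1$ be an integer, and let $u_k$, $k\in B_m$, be trigonometric polynomials with spectra in $(n_{k-\ell},n_k]$. Then
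$$
	\Big\|\max_{N\in B_m}\Big|\sum_{k=2^m}^Nu_k\Big|\,\Big\|_2^2\le C\ell\sum_{k\in B_m}\|u_k\|_2^2.
$$
\end{Le}
\begin{proof}
For a residue~$a$ modulo~$\ell$, let $U_a$ be the sum of the $u_k$ with $k\equiv a$. The corresponding intervals $(n_{k-\ell},n_k]$ are disjoint, lie on the positive half-line, and go from left to right as $k$ grows. So the sum of the $u_k$ with $k\equiv a$ and $k\le N$ is either zero or a partial Fourier sum of~$U_a$. By~\eqref{CH} and the Cauchy inequality, the left side is at most
$$
	C\Big(\sum_a\|U_a\|_2\Big)^2\le C\ell\sum_a\|U_a\|_2^2=C\ell\sum_{k\in B_m}\|u_k\|_2^2.\qedhere
$$
\end{proof}

We apply the functionals from Section~\ref{Prelim} to the pieces with a fixed number~$j$:
$$
	X_j(x)=X\big(\{g_{k,j}(x)\}_{k\ge1}\big),\qquad Y_{p,j}(x)=Y_p\big(\{g_{k,j}(x)\}_{k\ge1}\big).
$$
\begin{Le}\label{XY}
For $j\ge1$ and $2\le p<\infty$, we have
$$
	\|X_j\|_2^2\le C\,2^{-j}\sum_{k\ge1}\frac{\|g_{k,j}\|_2^2}{k},\qquad
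	\|Y_{p,j}\|_p^p\le2\sum_{k\ge1}\frac{\|g_{k,j}\|_p^p}{k}.
$$
\end{Le}
\begin{proof}
We replace the suprema over~$m$ in $X_j^2$ and $Y_{p,j}^p$ with sums. Since $2^{-m}\le2/k$ for $k\in B_m$, the second estimate follows at once. For the first, note that the blocks with $\ell_{m,j}=0$ contribute nothing. To the other blocks we apply Lemma~\ref{MergeL} with $\ell=\ell_{m,j}$, and use the inequality $2^{-2m}\ell_{m,j}\le8\cdot2^{-j}/k$.
\end{proof}

\section{Conclusion of the proof}\label{Conc}
The obvious bound $\|g_{k,j}\|_2^2\le C\lambda\|f\|_1$ is not enough, because $\sum1/k$ diverges. We need to know that a given interval~$Q$ affects only a few blocks. If $Q$ is much shorter than $1/n_k$, then its contribution to~$h_k$ is small by~\eqref{Beta}. If it is much longer than $1/s_{k,j+1}$, then $\chi_Q$ has little energy at the frequencies relevant to~$g_{k,j}$. The second effect is described by the following lemma, which is proved in the last section.
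\begin{Le}\label{Smooth2}
Let $h=\sum_Q\beta_Q\chi_Q$ be a bounded function, where the intervals~$Q$ are disjoint. Then for every $s\ge0$,
$$
	\sum_{|\xi|\ge s/2}|\widehat h(\xi)|^2\le4\sum_Q|\beta_Q|^2\min\{|Q|,1/s\}.
$$
\end{Le}
Together, the two effects give exactly the sum that appears in Fact~\ref{TailFact}.
\begin{Le}\label{Budget}
For $j\ge1$ and $2\le p<\infty$, we have
$$
	\sum_{k\ge1}\frac{\|g_{k,j}\|_p^p}{k}\le C_p\,L(2^{-j})\,\lambda^{p-1}\|f\|_1.
$$
\end{Le}
\begin{proof}
Put $v=(P_{s_{k,j}}-P_{s_{k,j+1}})h_k$. Then $|g_{k,j}|=|\Pi v|$ and $\|v\|_\infty\le C\lambda$. The multiplier that defines~$v$ is at most~$1$ in modulus and vanishes for $|\xi|<s_{k,j+1}/2$. By the $L^p$-boundedness of~$\Pi$,
$$
	\|g_{k,j}\|_p^p\le C_p\|v\|_p^p\le C_p\lambda^{p-2}\|v\|_2^2
	\le C_p\lambda^{p-2}\sum_{|\xi|\ge s_{k,j+1}/2}|\widehat h_k(\xi)|^2.
$$
Now Lemma~\ref{Smooth2}, combined with~\eqref{Beta} and~\eqref{Width}, yields
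$$
	\|g_{k,j}\|_p^p\le C_p\lambda^p\sum_Q|Q|\,\min\{1,n_k|Q|\}\,\min\Big\{1,\frac1{w_k(2^{-j})|Q|}\Big\}.
$$
We divide by~$k$ and sum over~$k$. For each~$Q$, we use Fact~\ref{TailFact} with $2^u=1/|Q|$. The result is at most $C_pL(2^{-j})\lambda^p\sum_Q|Q|$, as required.
\end{proof}

\paragraph{Proof of Theorem~\ref{ExMainT}.}
We choose
$$
	\kappa=\frac{1-\gamma}2,\qquad p=\frac2{\kappa\alpha},\qquad\eta_j=2^{-\kappa j}.
$$
Note that $p\ge4$ and $p>1/\alpha$. By Lemmas~\ref{XY} and~\ref{Budget} and hypothesis~\eqref{Cluster},
$$
	\|X_j\|_2\le C\,2^{-\kappa j}\big(\lambda\|f\|_1\big)^{1/2},\qquad
	\|Y_{p,j}\|_p\le C\,2^{\gamma j/p}\big(\lambda^{p-1}\|f\|_1\big)^{1/p}.
$$
We apply Fact~\ref{CesFact} with $\eta=\eta_j$ to the $j$th term in~\eqref{Pieces}. This gives the pointwise estimate
$$
	\Ces_*^\alpha\big\{e(n_k\cdot)T_{n_k}h_k\big\}\le C(F_1+F_2),
$$
where
$$
	F_1=\sum_{j\ge1}\eta_j^{\alpha-1}X_j,\qquad F_2=\sum_{j\ge1}\eta_j^{\alpha-1/p}\,Y_{p,j}.
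$$
Since $\kappa+\gamma\le1$, we have
$$
	\eta_j^{\alpha-1}2^{-\kappa j}=2^{-\kappa\alpha j},\qquad
	\eta_j^{\alpha-1/p}2^{\gamma j/p}=2^{-(\kappa\alpha-(\kappa+\gamma)/p)j}\le2^{-\kappa\alpha j/2}.
$$
So both series converge in norm, and
$$
	\|F_1\|_2^2\le C\lambda\|f\|_1,\qquad\|F_2\|_p^p\le C\lambda^{p-1}\|f\|_1.
$$
Therefore, $F_1+F_2\le2\lambda$ outside a set of measure $C\|f\|_1/\lambda$. By Lemma~\ref{Replace}, we also have $\Ces_*^\alpha\{R_{n_k}b\}\le C\lambda$ outside a set of measure $C\|f\|_1/\lambda$. As was explained in Section~\ref{Decomp}, this proves~\eqref{Goal}.\qed

\section{Counterexamples}\label{Counter}
Here we prove Theorem~\ref{SharpT}. By Stein's theorem, it suffices to build sequences for which $\sigma_*^1$ is not of weak type $(1,1)$. We will use the obvious inequality
\begin{equation}\label{Block}
	\Big|2^{-m}\sum_{k\in B_m}S_{n_k}F\Big|\le3\sigma_*^1F
\end{equation}
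and the following identity. If $F(x)=f(Hx)$ with a positive integer~$H$, then
\begin{equation}\label{Dilate}
	S_nF(x)=(S_{\lfloor n/H\rfloor}f)(Hx).
\end{equation}
\begin{Rem}\label{Kolm}
For every $t>0$, there exist an integer~$K$ and a trigonometric polynomial~$f$ of degree at most~$K$ such that $\|f\|_1\le1$ and the union of the sets $G_i=\{|S_if|>t\}$, $1\le i\le K$, has measure greater than~$\frac12$.
\end{Rem}
\begin{proof}
Normalize Kolmogorov's function so that its norm is~$\frac13$, and take its de la Vall\'ee-Poussin mean of sufficiently high order.
\end{proof}

In both constructions we put $n_1=1$ and proceed by stages $t=1,2,\dots$. At stage~$t$, we take $f$, $K$, and $G_i$ from Fact~\ref{Kolm}, and we assume that $n_k$ has already been defined on the blocks $B_m$ with $m<M$, where $M\ge1$.

\paragraph{Small gaps.}
First, we continue the sequence by the rule $n_{k+1}=\lceil(1+c_k/k)n_k\rceil$ through several more blocks. After increasing~$M$ in this way, we may assume that $c_k\le1/(K+1)$ for $k\ge2^M-1$. Let $H\ge2n_{2^M-1}$ be a multiple of~$2^{M+K}$. For $1\le i\le K$ and $m=M+i-1$, we set
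$$
	n_k=H\big(i-1+k2^{-m}\big),\qquad k\in B_m.
$$
Then $iH\le n_k<(i+1)H$. If $k\in B_m$ and $k+1$ belongs to the same stage, we have
$$
	\frac{n_{k+1}-n_k}{n_k}\ge\frac{2^{-m}}{K+1}\ge\frac{c_k}k.
$$
At $k=2^M-1$ the required inequality follows from the choice of~$H$. Thus, condition~1) is fulfilled.

Put $F(x)=f(Hx)$. By~\eqref{Dilate}, $S_{n_k}F(x)=(S_if)(Hx)$ for all $k\in B_{M+i-1}$. By~\eqref{Block}, we get $\sigma_*^1F>t/3$ on a set of measure greater than~$\frac12$, while $\|F\|_1\le1$. Since $t$ is arbitrary, the weak type estimate fails.

\paragraph{The exponent $\gamma=1$.}
This time, the $m$th block will consist of $m$ clusters placed along an arithmetic progression. Such a block imitates a single partial sum on a set of measure comparable to~$1/m$, and the series $\sum1/m$ diverges.

We choose an integer $D>2K$ so large that the measure
$$
	\mu=\frac1D\sum_{a=0}^{D-1}f(a/D)\,\delta_{a/D}
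$$
has total variation at most~$2$. Then $\widehat\mu(\xi)=\widehat f(\xi)$ for $|\xi|\le K$, whence $S_i\mu=S_if$ for $i\le K$. The set $Z=\{x\colon|Dx|_\T\ge\frac18\}$ has measure~$\frac34$. For $x\in Z$ and $y$ in the support of~$\mu$, we have $|\sin\pi(x-y)|\ge1/(4D)$.

Let $d$ be a positive multiple of~$D$, and let $r\ge1$ be an integer. Since $dy$ is an integer, the numerators of the Dirichlet kernels of orders $i+rd$ and~$i$ at the point $x-y$ differ by at most $2\pi r|dx|_\T$. Putting $\rho=1/(16\pi D)$, we conclude that
\begin{equation}\label{Imitate}
	|S_{i+rd}\,\mu(x)-S_if(x)|\le1\quad\mbox{if}\quad i\le K,\quad x\in Z,\quad r|dx|_\T\le\rho.
\end{equation}

For $m\ge M$, define $i_m\in\{1,\dots,K\}$ by $i_m\equiv m\pmod K$. We choose positive multiples~$d_m$ of~$D$ one after another so that $d_{m+1}>4(m+1)d_m$ and the set
$$
	U_m=\{x\colon|d_mx|_\T\le\rho/m\}
$$
covers at least the fraction $\rho/m$ of the set
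$$
	\T\setminus\bigcup\{U_{m'}\colon M\le m'<m,\ i_{m'}=i_m\}.
$$
This is possible because, for any measurable set~$W$ and any arc~$J$, the measure of $\{x\in W\colon dx\in J\}$ tends to $|W|\,|J|$ as $d\to\infty$.

The series $\sum\rho/m$ diverges along each residue class. So there is $M'>M$ such that, for every~$i$, the sets~$U_m$ with $M\le m<M'$ and $i_m=i$ cover~$\T$ up to a set of measure less than $1/(8K)$. Since $|Z\cap\bigcup_iG_i|>\frac14$, the set
$$
	G=\bigcup_{M\le m<M'}\big(Z\cap G_{i_m}\cap U_m\big)
$$
has measure greater than~$\frac18$.

Now we take an integer $H\ge2^{M'}$. For $M\le m<M'$ and $k\in B_m$, we set
\begin{gather*}
	a_m=Hd_m,\qquad r_k=1+\big\lfloor m(k-2^m)2^{-m}\big\rfloor,\\
	n_k=H(i_m+r_kd_m)+k-2^m.
\end{gather*}
Then $1\le r_k\le m$ and $\lfloor n_k/H\rfloor=i_m+r_kd_m$. We put $a_0=1$ and make $H$ so large that $a_M>4Ma_{M-1}$. As a result, for all $m\ge0$ we have
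\begin{equation}\label{Sep}
	a_m\le n_k\le(m+1)a_m\quad(k\in B_m),\qquad a_{m+1}>4(m+1)a_m.
\end{equation}
In particular, the sequence is strictly increasing.

Let $f_1$ be a de la Vall\'ee-Poussin mean of~$\mu$ whose order is so high that $S_nf_1=S_n\mu$ for all the values $n=i_m+r_kd_m$ of this stage. Put $F(x)=f_1(Hx)$, so that $\|F\|_1\le6$. Suppose $Hx\in Z\cap G_{i_m}\cap U_m$. By~\eqref{Dilate} and~\eqref{Imitate}, all the numbers $S_{n_k}F(x)$, $k\in B_m$, lie within distance~$1$ of $(S_{i_m}f)(Hx)$. By~\eqref{Block}, we get $\sigma_*^1F>(t-1)/3$ on a set of measure $|G|>\frac18$. So the weak type estimate fails again.

It remains to estimate $L(\eps)$. Let $m\ge4/\eps$, $k\in B_m$, and $k'=k-\lfloor\eps k\rfloor$. Then $k-k'\ge2^m/m$. If $k'\in B_m$, this implies that $r_k>r_{k'}$ and $w_k(\eps)\ge a_m$. Otherwise, $n_{k'}\le ma_{m-1}<a_m/4$ by~\eqref{Sep}. In both cases, the inclusion $k\in E(\eps,s)$ forces
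$$
	a_m/2\le s\le2(m+1)a_m.
$$
By~\eqref{Sep}, for a given~$s$ this can happen for at most one~$m$. Every block contributes at most~$1$ to the sum $\sum1/k$, and there are at most $4/\eps+1$ blocks with $m<4/\eps$. Hence $L(\eps)\le4/\eps+2\le5/\eps$, and Theorem~\ref{SharpT} is proved.

\section{Smoothness estimates}
It remains to verify Lemmas~\ref{Smooth1} and~\ref{Smooth2}.

\paragraph{Proof of Lemma~\ref{Smooth1}.}
Let $a(y)=y\,\psi(y/s)\chi_{(-\infty,0]}(y)$, so that
$$
	K_s'(t)=2\pi i\sum_{\xi\in\mathbb{Z}}a(\xi)e(\xi t).
$$
The function~$a$ is continuous and compactly supported, and its second distributional derivative is a finite measure~$\nu$. By scaling, the total variation of~$\nu$ does not depend on~$s$. The second differences of~$a$ are given by
$$
	\Delta^2a(\xi)=a(\xi+1)-2a(\xi)+a(\xi-1)=\int\big(1-|y-\xi|\big)_+\,d\nu(y).
$$
Hence $\sum_\xi|\Delta^2a(\xi)|\le C$. The lemma follows from the identity
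$$
	\sum_\xi\Delta^2a(\xi)e(\xi t)=-4\sin^2(\pi t)\sum_\xi a(\xi)e(\xi t).
$$

\paragraph{Proof of Lemma~\ref{Smooth2}.}
For $s=0$, the claim follows from Parseval's identity. Let $s>0$. If $|\xi|\ge s/2$, then
$$
	s\int_0^{1/s}|e(\xi t)-1|^2\,dt=2-2\,\frac{\sin(2\pi\xi/s)}{2\pi\xi/s}\ge2-\frac2\pi>1.
$$
Therefore,
$$
	\sum_{|\xi|\ge s/2}|\widehat h(\xi)|^2\le\sup_{0\le t\le1/s}\|h(\cdot+t)-h\|_2^2.
$$
For given $x$ and~$t$, at most two of the differences $\chi_Q(x+t)-\chi_Q(x)$ are nonzero. So we have
$$
	|h(x+t)-h(x)|^2\le2\sum_Q|\beta_Q|^2\,\big|\chi_Q(x+t)-\chi_Q(x)\big|.
$$
The integral of the last factor over~$x$ is at most $2\min\{|Q|,t\}$, which completes the proof.

\end{document}
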